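# Sharp Relaxation of Driven Diffusion with Space-Dependent Hopping Rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how the asymmetric exclusion process between reflecting walls reaches its steady state when the hopping rates vary from bond to bond. For a constant force, arbitrary mobilities and any particle number, the mixing time equals the mean time $T$ needed to carry all particles across the chain, up to an error $O(\sqrt{\xi_tT})$. Here $\xi_t$ is the correlation time, and the order of the error is optimal in general. We find $T$ up to constant factors and obtain an explicit necessary and sufficient condition for abrupt relaxation (cutoff). The proof rests on positivity properties of the Temperley–Lieb algebra. A second argument gives cutoff for bounded rates and a space-dependent force bounded away from zero, also with many species of particles.

PACS numbers: 05.40.-a, 02.50.Ga, 75.10.Jm

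---

The relation between lattice gases and quantum spin chains has long been used to study how a driven system forgets its initial state. Sandow and Schütz [1] showed that the asymmetric exclusion process between reflecting walls is $U_q[SU(2)]$-symmetric if the force is constant, however the mobility varies. They identified the correlation time $\xi_t$ with the inverse one-particle gap and computed it for equal mobilities; for the gap see also [2,3]. But $\xi_t$ describes only the last stage of relaxation. The mixing time, after which every initial state is forgotten, can be much longer.

For equal rates the mixing time is of the order of the length $L$ [4]. Labbé and Lacoin [5] proved that the distance to equilibrium falls abruptly, a phenomenon called cutoff, and Bufetov and Nejjar [6] found its profile. These proofs use an explicit hydrodynamic limit or exact solvability. In a disordered medium with a uniformly positive force the order $L$ is known [7], and there are polynomial bounds when the force changes sign [8]. Cutoff with inhomogeneous rates has been characterized for one particle [9]. For symmetric exclusion it has been proved under regularity assumptions on the medium [10,11]. To our knowledge it has remained open for partially asymmetric many-particle systems, even with a single slow bond.

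In this letter we settle the question for the whole family of models in [1] at fixed nonzero force. As in [4] we study the time at which the fully packed state is first reached. If backward jumps are forbidden this is a last passage time, whose variance can be bounded by a known martingale method [12]. Our main task is to control the backward jumps. A space-dependent force is treated at the end.

---

A configuration is a word $\eta\in\{0,1\}^L$ with $N$ particles, $1\le N\le L-1$. Bond $x$ joins the sites $x$ and $x+1$. On it the pair $10$ becomes $01$ at rate $\beta_x>0$, and the reverse jump has rate $\alpha_x>0$. We write $\eta^x$ for the result of the exchange and $R(\eta)$ for the set of bonds carrying $10$. Let $\mathcal L$ be the generator acting on observables, $P_t=e^{t\mathcal L}$, and $\pi$ the steady state, which obeys detailed balance. The inverse spectral gap is $\xi_t$.

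We fix $0<q<1$; the case $q>1$ follows by reflection. Put
$$Q=q^2,\qquad \gamma=(1-q)^2,\qquad K=\prod_{n\ge1}(1-Q^n)^{-1},\qquad \beta_*=\min_x\beta_x .$$
A constant force means
$$\alpha_x=Q\beta_x\quad\text{for all }x. \tag{1}$$
The distance to equilibrium and the mixing time are
$$d(t)=\max_\eta\|P_t(\eta,\cdot)-\pi\|_{\rm TV},\qquad t_{\rm mix}(\varepsilon)=\inf\{t:d(t)\le\varepsilon\}. \tag{2}$$
A sequence of systems has cutoff if $t_{\rm mix}(\varepsilon)/t_{\rm mix}(1-\varepsilon)\to1$ for all $\varepsilon\in(0,1)$.

Let $\bot=1^N0^{L-N}$ and $\top=0^{L-N}1^N$, and let $\tau$ be the time of the first visit to $\top$. Unless stated otherwise the process starts from $\bot$. We set $T=E\tau$ and
$$\Theta=\sum_x\frac1{\beta_x}+\max_x\frac{m_x}{\beta_x},\qquad m_x=\min(x,L-x,N,L-N). \tag{3}$$

Our main result is the following. *Under (1), for all $L$, $N$ and $\beta_1,\dots,\beta_{L-1}>0$,*
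$$\frac{\Theta}{3}\le T\le C\Theta,\qquad \frac1{K\beta_*}\le\xi_t\le\frac1{\gamma\beta_*}, \tag{4}$$
$$\operatorname{Var}\tau\le C\,\xi_tT,\qquad |t_{\rm mix}(\varepsilon)-T|\le C_\varepsilon\sqrt{\xi_tT}. \tag{5}$$
*A sequence of such systems with fixed $q$ has cutoff if and only if*
$$\beta_*\Theta\to\infty. \tag{6}$$
Constants $c,C>0$ may change from line to line and depend only on $q$, while $C_\varepsilon$ also depends on $\varepsilon$.

For a space-dependent force we assume instead
$$1\le\beta_x\le B,\qquad 0<\alpha_x\le Q\beta_x . \tag{7}$$
*Under (7), with constants that may also depend on $B$,*
$$cL\le T\le CL,\qquad |t_{\rm mix}(\varepsilon)-T|\le C_\varepsilon\sqrt L\,\ln L, \tag{8}$$
*so there is always cutoff as $L\to\infty$.*

We begin with facts that need only $\alpha_x\le Q\beta_x$. Let $X_1<\dots<X_N$ be the particle positions and $h_x=\sum_{y>x}\eta_y$ the heights. Write $\eta\le\zeta$ if $X_i(\eta)\le X_i(\zeta)$ for all $i$, or equivalently $h_x(\eta)\le h_x(\zeta)$ for all $x$. This order is generated by jumps to the right. It is preserved if all copies of the process use the same Poisson clocks for right and left jumps on each bond.

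The displacements of the particles from $\top$ form a partition $\nu$, and $\pi(\eta)\le Q^{|\nu|}\pi(\top)$. Hence $\pi(\top)\ge1/K$. The function $u(\eta)=E_\eta\tau$ is decreasing and satisfies
$$\mathcal Lu=-1+\frac{1_\top}{\pi(\top)},\qquad u(\eta)=\frac1{\pi(\top)}\int_0^\infty[P_t(\top,\top)-P_t(\eta,\top)]\,dt . \tag{9}$$

All copies have merged by time $\tau$, so $d(t)\le P(\tau>t)$. For a lower bound let $S=\{u\le r\}$. Then $\pi(S)\ge1-\pi(u)/r$, and from $S$ the state $\top$ is reached within time $2r$ with probability at least $1/2$. Thus $P_t(\bot,S)\le2P(\tau\le t+2r)$, and for $3r\le T$,
$$d(T-3r)\ge1-\pi(u)/r-2\operatorname{Var}\tau/r^2 .$$
With Chebyshev's inequality for the upper bound, this gives
$$|t_{\rm mix}(\varepsilon)-T|\le C_\varepsilon\big(\sqrt{\operatorname{Var}\tau}+\pi(u)\big). \tag{10}$$

Finally, $h_x$ must grow by $m_x$ and grows at rate at most $\beta_x$, so $T\ge m_x/\beta_x$. The observable $\sum_{x<X_1}1/\beta_x$ has drift at most $1$, so $T\ge\sum_{x\le L-N}1/\beta_x$. The rightmost hole gives $T\ge\sum_{x\ge L-N}1/\beta_x$ in the same way. Together these yield $T\ge\Theta/3$.

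---

We now assume (1) and turn to the algebraic structure. Write $\mathcal L=\sum_x\beta_x\ell_x$. Up to a constant factor the $\ell_x$ are the Temperley–Lieb generators of [1].

Let $\rho$ be a word with $L-2$ sites and $N-1$ particles. Denote by $\rho[x,10]$ and $\rho[x,01]$ the words obtained by inserting the indicated pair at the sites $x,x+1$. Both insertions preserve and reflect the order. Let $k_x(\rho)=\sum_{y\ge x}\rho_y$ count the particles to the right of the pair, and define
$$D_xf(\rho)=Q^{-k_x(\rho)}\big(f(\rho[x,01])-f(\rho[x,10])\big),\qquad D_0=D_L=0. \tag{11}$$
Then
$$D_x\ell_y=\begin{cases}\ell_yD_x,&y\le x-2,\\ QD_{x-1},&y=x-1,\\ -(1+Q)D_x,&y=x,\\ D_{x+1},&y=x+1,\\ \ell_{y-2}D_x,&y\ge x+2.\end{cases} \tag{12}$$

Only $y=x\pm1$ needs checking. Let $\nabla_x=Q^{k_x}D_x$ be the plain difference. Inspection of three sites gives:

- If $\rho_x=0$, then $\nabla_x\ell_{x+1}=\nabla_{x+1}$ and $k_x=k_{x+1}$.
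- If $\rho_x=1$, then $\nabla_x\ell_{x+1}=Q\nabla_{x+1}$ and $k_x=k_{x+1}+1$.
- If $\rho_{x-1}=0$, then $\nabla_x\ell_{x-1}=Q\nabla_{x-1}$ and $k_x=k_{x-1}$.
- If $\rho_{x-1}=1$, then $\nabla_x\ell_{x-1}=\nabla_{x-1}$ and $k_x=k_{x-1}-1$.

This proves (12). Summing over $y$,
$$D_x\mathcal L=\beta_{x+1}D_{x+1}+Q\beta_{x-1}D_{x-1}-(1+Q)\beta_xD_x+\mathcal L^{(x)}D_x . \tag{13}$$
Here $\mathcal L^{(x)}$ is a generator of the same form on $L-2$ sites, with rates $\beta_1,\dots,\beta_{x-2},0,\beta_{x+2},\dots,\beta_{L-1}$.

Equation (13) applies again to $\mathcal L^{(x)}$. By induction, for each fixed $n$ the numbers $D_{x_n}\cdots D_{x_1}P_tf(\rho)$ obey a closed linear differential system with nonnegative off-diagonal coefficients. Hence *if all $n$-fold derivatives of $f$ have the same weak sign, so have those of $P_tf$.* This sign structure of the Temperley–Lieb algebra was used in [3] to order energy levels. We apply it to $1_\top$ and $1_\bot$.

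Each $D_x1_\top$ is a nonnegative multiple of $1_\top$ for the shorter chain. So all derivatives of $P_t1_\top$ are nonnegative. By (9), the cases $n=1,2$ show that
$$g_x(\rho):=-\beta_xD_xu(\rho)\quad\text{is nonnegative and increasing in }\rho. \tag{14}$$

Each $D_x1_\bot$ is a nonpositive multiple of $1_\bot$. So the $n$-fold derivatives of the density $\psi=P_t(\bot,\cdot)/\pi=P_t1_\bot/\pi(\bot)$ have sign $(-1)^n$. Every function can be expanded as
$$\psi(\eta)=\sum_{\kappa\ge\eta}\hat\psi(\kappa),\qquad \hat\psi(\kappa)=\sum_{S\subset R(\kappa)}(-1)^{|S|}\psi(\kappa^S),$$
where $\kappa^S$ is $\kappa$ with the jumps in $S$ performed. It suffices to check this on the basis functions $1\{\cdot\le\zeta\}$, for which
$$\hat\psi(\kappa)=1\{\kappa\le\zeta\}\prod_{x\in R(\kappa)}\big(1-1\{\kappa^x\le\zeta\}\big)=1\{\kappa=\zeta\}.$$
The $n$ bonds of $R(\kappa)$ share no site, so $(-1)^n\hat\psi(\kappa)$ is a positive multiple of an $n$-fold derivative of $\psi$. Therefore $\hat\psi\ge0$. With $\pi_\kappa=\pi(\,\cdot\mid\eta\le\kappa)$ we obtain
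$$P_t(\bot,\cdot)=\sum_\kappa p_t(\kappa)\,\pi_\kappa,\qquad p_t\ge0,\qquad\sum_\kappa p_t(\kappa)=1. \tag{15}$$
At every time the system is thus a mixture of steady states below a ceiling. For one particle this is the strong stationary duality of [13]. In general it strengthens the monotonicity of the density [14].

We need three properties of the measures $\pi_\kappa$, for chains of any size. Put $w(\eta)=Q^{-\sum_iX_i}$ and $W(\kappa)=\sum_{\eta\le\kappa}w(\eta)$, so that $\pi_\kappa=w/W(\kappa)$ below $\kappa$.

First, $\{\eta\le\kappa\}$ is a distributive lattice on which $w(\eta\vee\zeta)w(\eta\wedge\zeta)=w(\eta)w(\zeta)$. By the FKG inequality [15], increasing functions are positively correlated under $\pi_\kappa$. In particular,
$$\pi_{\kappa'}(f)\le\pi_\kappa(f)\qquad\text{for }\kappa'\le\kappa\text{ and increasing }f. \tag{16}$$

Second,
$$\pi_\kappa\big(X_i=X_i(\kappa)\big)\ge\frac1K,\qquad \pi_\kappa\big(X_i\le X_i(\kappa)-n\big)\le\frac{Q^n}{1-Q}. \tag{17}$$
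By (16) we may replace $\kappa$ by the smallest configuration with the same $X_i$. Then the first $i-1$ particles are frozen at the left wall, and the others form one block. The displacements from this block form a partition $\nu$ of weight $Q^{|\nu|}$, whose largest part belongs to particle $i$. The normalization is at most $K$. Deleting the largest part shows that it equals $n$ with probability at most $Q^n$. This gives (17).

Third, by detailed balance the jumps within $\{\eta\le\kappa\}$ cancel in pairs, so
$$\sum_{\eta\le\kappa}w(\eta)\mathcal Lf(\eta)=\sum_{\eta\le\kappa}\ \sum_{x:\,\eta^x\not\le\kappa}\beta_xw(\eta)\,[f(\eta^x)-f(\eta)]. \tag{18}$$
We call the jumps on the right-hand side exits. Equation (18) implies $\pi_\kappa(\mathcal Lf)\ge0$ for increasing $f$, even if some rates vanish. For $f=-u$, every exit contributes a nonnegative amount, and by (9) their sum is at most $W(\kappa)$.

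---

We can now bound the fluctuations of $\tau$. The first step is
$$\beta_x[u(\eta)-u(\eta^x)]\le K^2\qquad\text{for }x\in R(\eta). \tag{19}$$
For $\eta=\rho[x,10]$ the left side is $Q^{k_x(\rho)}g_x(\rho)$. By (14) we may replace $\rho$ by the largest word with the same $k_x$. Then $\eta$ consists of at most two blocks of particles. A configuration below $\eta$ equals $\eta$ once the leftmost particle of each block is in place. So (17) and the FKG inequality give $w(\eta)/W(\eta)\ge K^{-2}$. Keeping only the exit $\eta\to\eta^x$ in (18), with $\kappa=\eta$, proves (19).

The second step compares different bonds. By (9) we have $D_x\mathcal Lu\ge0$, which by (13) reads
$$(1+Q)g_x\ge g_{x+1}+Qg_{x-1}+\beta_x^{-1}\mathcal L^{(x)}g_x .$$
Average this with $\pi_\sigma$, where $\sigma$ is any configuration of the shorter chain. The last term has nonnegative mean by (14) and (18). Hence $\pi_\sigma(g_y)-Q\pi_\sigma(g_{y-1})$ is nonincreasing in $y$, and for $y>x$ it is at most $\pi_\sigma(g_x)$. Iteration gives
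$$\pi_\sigma(g_y)\le\frac{\pi_\sigma(g_x)}{1-Q}\qquad\text{for }y\ge x. \tag{20}$$

The third step is the central one. Let
$$A(\eta)=\sum_{y\in R(\eta)}\beta_y[u(\eta)-u(\eta^y)]$$
be the rate at which forward jumps lower $u$. For $\eta\ne\top$, backward jumps raise $u$ at rate $A-1$. Both rates could a priori be large. We claim that for every $\kappa$,
$$\pi_\kappa(A)\le C_1:=5K^2(1-Q)^{-3}. \tag{21}$$

Since $w(\rho[y,10])=w(\rho)Q^{-y-2k_y(\rho)}$, we have $W(\kappa)\pi_\kappa(A)=\sum_ya_y$ with
$$a_y=\sum_{\rho:\ \rho[y,10]\le\kappa}w(\rho)\,Q^{-y-k_y(\rho)}g_y(\rho). \tag{22}$$
There are four kinds of bonds.

(i) *The bond $x$ belongs to $R(\kappa)$.* Write $\kappa=\sigma[x,10]$. The sum (22) runs over $\rho\le\sigma$, so
$$a_x\le M_x:=Q^{-x-k_x(\sigma)}\,W(\sigma)\,\pi_\sigma(g_x).$$
The terms with $k_x(\rho)=k_x(\sigma)$ are exits. This event is increasing on $\{\rho\le\sigma\}$. It has $\pi_\sigma$-probability at least $1/K$: apply (17) to the first particle of $\sigma$ at or to the right of $x$, the event being certain if there is none. By (14) and the FKG inequality, the exits through $x$ contribute at least $M_x/K$. Hence (18) gives
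$$\sum_{x\in R(\kappa)}M_x\le K\,W(\kappa). \tag{23}$$

(ii) *$\kappa_y=0$ and $\kappa$ has a particle to the left of $y$.* Let the nearest one be particle $i$, at site $x\in R(\kappa)$. If $i=N$, then $a_y=0$. Otherwise $X_{i+1}(\kappa)=x+r+1$ for some $r$, and $x<y\le x+r$.

Take $\sigma$ as in (i). Its particles are at $X_j(\kappa)$ for $j<i$ and at $X_{j+1}(\kappa)-2$ for $j\ge i$. Let $\sigma'$ be $\sigma$ with particle $i$ moved back from $x+r-1$ to $x$. Then $k_y(\sigma')=k_x(\sigma)-1$, and by (17),
$$W(\sigma')\le \frac{Q^{r-1}}{1-Q}\,W(\sigma).$$

Every $\rho$ in (22) satisfies $\rho\le\sigma'$. Indeed, the inserted particle has a label $l>i$, because $y>X_i(\kappa)$. For $j\le i$ we get $X_j(\rho)\le X_j(\kappa)=X_j(\sigma')$. For $i<j<l$ we get $X_j(\rho)<y\le X_j(\sigma')$. For $j\ge l$ we get $X_j(\rho)\le X_{j+1}(\kappa)-2=X_j(\sigma')$.

Using (16) and (20) we conclude that
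$$a_y\le Q^{-y-k_y(\sigma')}W(\sigma')\,\pi_{\sigma'}(g_y)\le\frac{Q^{x+r-y}}{(1-Q)^2}\,M_x .$$
By (23), all bonds of this kind together contribute at most $K(1-Q)^{-3}W(\kappa)$.

(iii) *$y<X_1(\kappa)$.* By (19) and (17),
$$a_y\le K^2W(\kappa)\,\pi_\kappa(X_1\le y)\le K^2W(\kappa)\,\frac{Q^{X_1(\kappa)-y}}{1-Q}.$$
These bonds contribute at most $K^2(1-Q)^{-2}W(\kappa)$.

(iv) *The bond carries $11$ in $\kappa$.* Reflect the chain and exchange particles with holes. This gives a model of the same type and preserves the order, $\pi$ and $u$. The bond now carries $00$, so it is covered by (ii) or (iii).

Adding the contributions proves (21).

The last step is to integrate (21) along the trajectory. Dynkin's formula, applied to $\int_0^\infty(P_tA-\pi(A))\,dt$, gives
$$E\int_0^\tau A(\eta_t)\,dt=T\pi(A)+\int_0^\infty[P_tA(\bot)-P_tA(\top)]\,dt .$$
In (15) we have $p_t(\top)=P_t(\bot,\top)/\pi(\top)$. By (15) and (21),
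$$P_tA(\bot)\le p_t(\top)\pi(A)+(1-p_t(\top))C_1 .$$
Reversibility and monotonicity give $P_t(\top,\cdot)\ge p_t(\top)\pi$, so $P_tA(\top)\ge p_t(\top)\pi(A)$. Also $\int_0^\infty(1-p_t(\top))\,dt\le T$ by (9), since $P_t(\top,\top)\ge\pi(\top)$. As $\pi(A)=\pi_\top(A)\le C_1$, we obtain
$$E\int_0^\tau A(\eta_t)\,dt\le2C_1T. \tag{24}$$

The martingale $Y_t=u(\eta_{t\wedge\tau})+t\wedge\tau$ starts at $T$ and ends at $\tau$. By (19) its jumps have size at most $K^2/\beta_*$. Their absolute values accumulate at rate $2A-1$. Its quadratic variation therefore gives
$$\operatorname{Var}\tau\le\frac{K^2}{\beta_*}\,E\int_0^\tau 2A(\eta_t)\,dt\le\frac{4K^2C_1}{\beta_*}\,T. \tag{25}$$

---

It remains to express the two time scales through the rates. Let $f$ be nonconstant with $\mathcal Lf=-\lambda f$. Choose $(x,\rho)$ maximizing $q^{-x}\beta_x|D_xf(\rho)|$, and choose the sign of $f$ so that $D_xf(\rho)>0$. At this point the last term of (13) is nonpositive, so $\lambda\ge(1+Q-2q)\beta_x\ge\gamma\beta_*$.

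Conversely, the indicator of $S=\{h_x<h_x(\top)\}$ has Dirichlet form at most $\beta_x\pi(S)$ and variance at least $\pi(S)/K$. So the gap is at most $K\beta_*$. This proves the bounds on $\xi_t$ in (4).

By (9) and the spectral decomposition, $\pi(u)\le K\xi_t$. Since also $\pi(u)\le T$, we have $\pi(u)\le\sqrt{K\xi_tT}$. Now (5) follows from (10) and (25).

For the upper bound on $T$ we use the observables $Q^{h_x}$, which obey closed one-particle equations [16]. Put $z=L-N$ and
$$v_x(\eta)=q^{x-L-N}\big(Q^{h_x(\eta)}-Q^{h_x(\top)}\big)\ge0,\qquad v_0=v_L=0.$$
We have $\mathcal LQ^{h_x}=\beta_x(1-Q)Q^{h_x}(\eta_{x+1}-\eta_x)$ and $q^{x-L-N}Q^{h_x(\top)}=q^{-|x-z|}$. It follows that
$$\mathcal Lv_x=\beta_x\big[qv_{x-1}+qv_{x+1}-(1+Q)v_x+(1-Q)1\{x=z\}\big]. \tag{26}$$
The difference $\phi_x(t)=P_tv_x(\bot)-P_tv_x(\top)$ solves the corresponding evolution equation without the source term, and $0\le\phi_x(0)\le q^{|x-N|-L}$. The function $v_z+(Q^{-1}-1)1_\top$ is decreasing, so $P_t(\top,\top)-P_t(\bot,\top)\le C\phi_z(t)$. By (9), for any $t_0\ge0$,
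$$T\le Kt_0+C\int_{t_0}^\infty\phi_z(t)\,dt . \tag{27}$$

Iterating Duhamel's formula writes $\phi_z$ as a sum of nonnegative terms $\phi^\omega$, one for each nearest-neighbour path $\omega=(\omega_0=z,\dots,\omega_n)$ of bonds. Whenever all factors below are positive,
$$\int_0^\infty e^{\lambda t}\phi^\omega(t)\,dt=\frac{\phi_{\omega_n}(0)}{\beta_{\omega_n}}\,G(\omega),\qquad G(\omega)=q^n\prod_{j=0}^n\frac1{1+Q-\lambda/\beta_{\omega_j}} .$$
Group the paths according to $m=\min_jm_{\omega_j}$. Paths of group $m$ stay in $I=[m,L-m]$, where $1/\beta_x\le\Theta/m$. For this group we choose $\lambda=\gamma m/(2\Theta)$. Then $e_x=\lambda/\beta_x$ satisfies $e_x\le\gamma/2$ on $I$, and $\sum_xe_x\le\gamma m/2$.

Let $r_x$ be the total weight $G$ of the paths in $I$ that start at $x$ and stop on first reaching $x+1$, with the last factor of the product omitted. Summing over excursions to the left gives
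$$r_x=\frac{q}{1+Q-e_x-qr_{x-1}},\qquad r_{m-1}=0 .$$
Define $s_x=e_x/q+qs_{x-1}$ with $s_{m-1}=0$. Then $qs_x\le(1-q)/2$ and $\sum_{x\in I}s_x\le Cm$. By induction,
$$r_x\le\frac q{1-qs_x}\le q(1+s_x)\le1 .$$
The same holds for passages to the left. The loops at a given bond thus have total weight at most $(1+Q-\gamma/2-2q)^{-1}=2/\gamma$. So the paths in $I$ from $x$ to $y$ have total weight at most $Ce^{Cm}q^{|x-y|}$.

Each path of group $m$ visits a bond $x\in\{m,L-m,z\}$ with $m_x=m$. For such a bond $|z-x|+|x-N|=L-2m$. Splitting the path there, we see that group $m$ contributes to the integral in (27) at most
$$Ce^{Cm-\lambda t_0}\sum_{x}\sum_y\frac{q^{|z-x|+|x-y|+|y-N|-L}}{\beta_y}\le C\,\Theta\,q^{-2m}e^{Cm-\gamma mt_0/(2\Theta)} ,$$
where $x$ takes at most three values. If $t_0$ is a large constant times $\Theta$, the sum over $m\ge1$ is at most $C\Theta$. This completes the proof of (4).

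If (6) holds, then $T/\xi_t\to\infty$ by (4), and (5) gives cutoff. Suppose instead that $\beta_*\Theta$ stays bounded along a subsequence. For $\varepsilon<1/2$ we then have $t_{\rm mix}(1-\varepsilon)\le2T=O(\xi_t)$, uniformly in $\varepsilon$. But every reversible chain satisfies $t_{\rm mix}(\varepsilon)\ge\xi_t\ln\frac1{2\varepsilon}$ [17]. Taking $\varepsilon$ small excludes cutoff. This proves the criterion (6).

Some special cases illustrate the result.

- At half filling, let one bond have $\beta_x\le1$ and all others $\beta_x=1$, a closed version of the blockage problem [18]. If the slow bond is in the middle, there is cutoff however small its rate. If it is next to a wall, there is cutoff exactly when $L\beta_x\to\infty$.
- Let the $\beta_x$ be independent with any common law on $(0,\infty)$, and let $\min(N,L-N)\to\infty$. The position $x$ of a slowest bond is uniform, so $\beta_*\Theta\ge m_x\to\infty$ in probability. Cutoff therefore holds in probability, with no moment assumption.
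- For $N=1$ and equal rates, the central limit theorem gives a transition of width of order $\sqrt L$. So (5) cannot be improved uniformly over the family, although particular members have a narrower transition [6].

---

Finally we allow the force to vary in space and assume (7). The relations (12) are lost. We replace them by a coupling argument, at the price of a logarithm.

Identify $\eta$ with a Young diagram. It contains the box $(i,j)$ if the $i$-th particle from the right has passed the $j$-th hole from the left. This box lies on bond $N-i+j$, and the order becomes inclusion. A *chain* is a sequence of boxes in which each step raises $i$ or $j$ by one, so that consecutive boxes lie on adjacent bonds. The *lag* $\delta(\eta,\zeta)$ is the largest number of boxes of a chain in $\zeta\setminus\eta$. It satisfies the triangle inequality.

To add or remove a chain of $k$ boxes, $k$ clocks must ring in order along a nearest-neighbour path. Counting paths gives
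$$P_\eta\big(\delta(\eta,\eta_t)>k\text{ or }\delta(\eta_t,\eta)>k\text{ for some }t\le s\big)\le L\,(2eBs/k)^k . \tag{28}$$

We next use an exponential Lyapunov function, in the spirit of [5,19]. Backward jumps increase $v_x$, so under (7) equation (26) holds with $\le$. Hence $V=\sum_xv_x/\beta_x$ satisfies $\mathcal LV\le-\gamma V+1$.

If $r\ge1$ boxes are missing on bond $x$, then $v_x=q^{-|x-z|}(Q^{-r}-1)$. The longest missing chain starting on that bond has $|x-z|+2r-1$ boxes. So for $\delta=\delta(\eta,\top)\ge1$,
$$c\,q^{-\delta}\le V(\eta)\le Cq^{-2\delta}.$$

Choose $t_1$ with $e^{-\gamma t_1}=1/4$, so that $P_{t_1}V\le V/4+1/\gamma$. If $V\le4/\gamma$, only boundedly many boxes are missing, and $\top$ is reached within time $t_1$ with probability at least some $p(q,B)>0$. Put $a=4/(\gamma p)$. The expectation $E_\eta[(V(\eta_{t_1})+a)1\{\tau>t_1\}]$ is at most $V(\eta)/2+a$ if $V(\eta)>4/\gamma$, and at most $(1-p/2)a$ otherwise. In both cases it is at most $(1-c)(V(\eta)+a)$. Iteration gives
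$$P_\eta(\tau>s)\le C(1+V(\eta))\,e^{-cs}. \tag{29}$$
It follows that $T\le CL$, while $T\ge\Theta/3\ge cL$. Also $\pi(u)\le C$, since $\pi(V)\le1/\gamma$.

We shall use the following consequence.

(∗) *If $\delta(\eta_0,\top)\le k$ and $t\ge Ck$, then with probability at least $1-Ce^{-cn}$ the process visits $\top$ during $[t,t+n]$ and has $\delta(\eta_s,\top)\le n$ throughout this interval.*

Indeed, $EV(\eta_t)\le C$. The visit follows from (29). The bound on the lag follows from the maximal inequality for the nonnegative supermartingale $V(\eta_{t+s})+n-s$, $0\le s\le n$.

Now let $n=\lceil C_2\ln L\rceil$ with $C_2$ large. We claim that
$$\delta(\eta,\zeta)\le n\quad\Longrightarrow\quad u(\eta)\le u(\zeta)+Cn . \tag{30}$$
We shall show that a head start of order $n$ lets $\eta$ overtake $\zeta$ with high probability.

Let $\zeta^+$ be the largest diagram with $\delta(\zeta,\zeta^+)\le\lceil20Bn\rceil$. By (28), the process $\zeta_s$ started from $\zeta$ stays inside $\zeta^+$ during $[0,n]$, except with probability $Le^{-n}$.

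Call a bond carrying $01$ a *tip*; tips correspond to maximal boxes. We enlarge $\zeta^+$ so as to separate its tips. Cut the lattice into blocks of $6n$ sites, the last possibly shorter, and pack the particles to the right in each block. Each block then contains the left site of at most one tip, so no tip is within $3n$ of both its neighbours. Wherever two consecutive tips are within $3n$ of each other, pack the particles between them to the right. This merges the two into one tip lying between them. The resulting diagram $\sigma\supset\zeta^+$ has tips more than $3n$ apart, and $\delta(\zeta^+,\sigma)\le9n$. Hence $\delta(\eta,\sigma)\le Cn$.

Imposing a ceiling means suppressing the addition of boxes outside it. With common clocks, the dynamics is monotone in both the initial diagram and the ceiling. For a maximal box $b$ of $\sigma$, let $[b]$ be the rectangle with corner $b$. These rectangles cover $\sigma$. The dynamics with ceiling $[b]$ is the original model on a shorter lattice, so (∗) applies to it.

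At time $-t$, where $t$ is a large constant times $n$, start the free process $\eta_s$ from $\eta$. At the same time start the processes $\eta^\sigma_s$ and $\eta^{[b]}_s$ with the indicated ceilings, from $\eta\cap\sigma$ and $\eta\cap[b]$. At time $0$ start a process $\sigma_s$ from $\sigma$, with ceiling $\sigma$. For $s\ge0$,
$$\eta^{[b]}_s\subset\eta^\sigma_s\subset\eta_s,\qquad \eta^\sigma_s\subset\sigma_s\subset\sigma .$$

Except with probability $CLe^{-cn}$, the conclusion of (∗) holds during $[0,n]$ for every rectangle. On this event any box of $[b]$ missing from $\eta^\sigma_s$ lies in the window of bonds at distance less than $n$ from the bond of $b$. These windows are disjoint and not adjacent. Outside them, $\eta_s^\sigma$ and $\sigma_s$ both have the heights of $\sigma$ throughout $[0,n]$. Inside the window of $b$ they agree at the moment when $\eta^{[b]}_s=[b]$. They continue to agree there, because an update involves only neighbouring heights.

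Thus $\eta_n\supset\eta_n^\sigma=\sigma_n\supset\zeta_n$, except with probability $CLe^{-cn}$. Since $u$ is decreasing and $0\le u\le CL$, we get $P_{t+n}u(\eta)\le P_nu(\zeta)+1$. By (9) we have $-1\le\mathcal Lu\le K$, and (30) follows.

By (28) and (30), an increment $Y_{j+1}-Y_j$ of the martingale is at most $Cn$ in absolute value, except with conditional probability $L^{-10}$. It is always at most $CL$, and it vanishes if $\tau\le j$. Hence
$$\operatorname{Var}\tau\le Cn^2(T+1)\le CL\ln^2L ,$$
and (10) proves (8).

The argument extends to the model in which all $L$ sites carry distinct labels. Two neighbours are exchanged at rate $\beta_x$ if the larger label is on the left, and at rate $\alpha_x$ otherwise. The $N$ largest labels form the process studied above, with passage time $\tau_N$ of mean $T_N$. Burkholder's inequality bounds the $L^{10}$ norm of a sum of $J$ martingale increments by $C\sqrt J$ times the largest $L^{10}$ norm of an increment. With $J=\lceil T_N+L^{2/3}\rceil$ it gives
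$$P(\tau_N>T_N+L^{2/3})\le C\,(L^{-1/6}\ln L)^{10}=o(1/L).$$
All copies of the labelled process have merged by time $\max_N\tau_N$, and it mixes no faster than its projections. Its mixing time is therefore $\max_NT_N+O(L^{2/3})$. The cutoff of the biased card shuffle [5] thus persists in every medium satisfying (7).

Our constants diverge as $q\to1$, so the crossover to symmetric diffusion is not covered. We also leave open whether the logarithm in (8) can be removed, and what happens when the force changes sign.
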